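\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{rem}{Remark}

\title[Modularity for Fano 3-folds]{A Modularity Theorem for Quantum Cohomology of Fano and Weak Fano 3-folds}
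\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the regularised quantum connection of a Fano 3-fold, over the whole torus of Novikov variables, is pulled back from an orthogonal modular variety determined by its Picard lattice. The same holds for weak Fano 3-folds with small anticanonical morphism, which have not been classified. The connection therefore has arithmetic monodromy and is of geometric origin, as mirror symmetry predicts. We assume that there is an anticanonical pencil with smooth total space whose members have at worst rational double points; this holds for 103 of the 105 families of Fano 3-folds. The proof uses neither a classification nor a candidate mirror.
\end{abstract}

\maketitle

\section{Introduction}

The quantum period of a Fano manifold is a generating function for its genus-zero Gromov--Witten invariants. Mirror symmetry predicts that its Laplace transform, the regularised quantum period, is a period of a family of algebraic varieties. In Golyshev's formulation \cite{Gol}, the conjecture says that the regularised quantum connection, which lives on the torus $T$ of Novikov variables, is of geometric origin. For the 17 families of Fano 3-folds of Picard rank one Golyshev found more: the connection comes from a modular curve. Strangeway \cite{Str} met the Ap\'ery numbers while computing the quantum period of a Fano 3-fold of rank two, and suggested that modularity might persist in higher rank. In this paper we prove that it does, by an argument which explains where the modular group comes from.

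We work with a smooth weak Fano 3-fold $X$ whose anticanonical morphism contracts no divisor ({\bfseries Assumption~1}). We also ask for an anticanonical pencil with smooth total space whose members have at worst rational double points ({\bfseries Assumption~2}). Such a pencil exists on every Fano 3-fold for which $|-K_X|$ has no base points, and whenever $-K$ is very ample on the anticanonical model. The weak Fano 3-folds in question have not been classified; see \cite{CM} for the rank two case.

The form $-K_X\cdot A\cdot B$ makes $\Pic X$ a lattice $N$ of signature $(1,\rho-1)$. Let $\Lambda$ be the sum of $N$ and a hyperbolic plane, and let $\DD$ be its period domain. We show ({\bfseries Theorem~\ref{thm:main}}) that the monodromy group of the regularised quantum connection is commensurable with $O(\Lambda)$, and that the mirror map is a dominant rational map from $T$ to an arithmetic quotient of $\DD$. Modular functions become rational functions of the Novikov variables, and the regularised quantum period is an algebraic function times a modular form of weight one. Golyshev's conjecture for the even cohomology of $X$ follows ({\bfseries Corollary~\ref{cor:mirror}}). When $\rho\leq9$ we obtain a mirror family of K3 surfaces with the lattice predicted by Dolgachev \cite{Dol}.

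The proof computes one function in two ways. Let $F$ be the generating function for rational curves in the members of the pencil. By Noether--Lefschetz theory $F$ is a theta lift. It therefore continues analytically to $\DD$, with logarithmic singularities along infinitely many rational hyperplanes which accumulate on the boundary. By the quantum Lefschetz theorem $F$ can also be read off from a first-order deformation of the regularised quantum connection. Up to a cubic polynomial, it is then invariant under monodromy modulo quadratic expressions in the periods. The monodromy must therefore permute the singular hyperplanes, and this forces it to preserve a lattice.

Earlier results on this question rest on explicit mirrors. The quantum periods of all Fano 3-folds are computed in \cite{CCGK}, and along the anticanonical line in $T$ they are known to be periods of Laurent polynomials. Modularity along that line is proved in \cite{Gol} for rank one and in \cite{Gal} for $G$-Fano 3-folds. The toric case is treated in \cite{Ueda}. The closest work is that of Doran, Harder, Katzarkov, Ovcharenko and Przyjalkowski \cite{DHKOP}. They show, case by case, that the fibres of the Landau--Ginzburg models of Fano 3-folds carry Dolgachev's lattice, and for very ample $-K_X$ that they deform in complete families. They match the deformation parameters with the Novikov variables for some of these families. Theorem~\ref{thm:main} is a statement about the Gromov--Witten invariants themselves, on all of $T$, and it applies where no mirror is known.

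Our tools are borrowed. The relation between curve counts and Noether--Lefschetz numbers is due to Maulik--Pandharipande \cite{MP}, and we need the Yau--Zaslow formula in all classes \cite{KMPS}. That a prepotential such as $F$ is a theta lift is an idea of Harvey--Moore \cite{HM}, which we use through Borcherds \cite{Bor}; see also \cite{OW}. Its transformation by quadratic forms is familiar from the heterotic string \cite{dWKLL}. The link between the regularised connection and twisted Gromov--Witten theory is studied in \cite{IMM}. The new step is to use the singularities of $F$ to determine the monodromy of the quantum connection of $X$.

We do not treat the two families of Fano 3-folds whose anticanonical system has base points. Nor do we compute the degree of the map from $T$ to the modular variety, which in rank one is known from \cite{Gol}. In the last section we return to Strangeway's 3-fold, and show that its two-variable quantum period is an algebraic function times a product of two elliptic periods.

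\section{Notation and Assumptions}

We work over $\C$ and write $\e(x)=e^{2\pi ix}$. Curve classes are taken modulo torsion.

\subsection{Weak Fano 3-folds and Anticanonical Pencils}
Let $X$ be a smooth projective 3-fold of Picard rank $\rho$, and put $D=-K_X$.

\begin{ass}
$D$ is nef and big, and the morphism $X\to X_0$ to the anticanonical model contracts at most finitely many curves.
\end{ass}

\begin{ass}
There is a pencil in $|D|$ whose total space $Y\subset X\times\PP^1$ is smooth, and whose members have at worst rational double points.
\end{ass}

The members are then K3 surfaces. If $\pi\colon Y\to\PP^1$ is the projection then $K_Y=\pi^*\OO(-1)$, so the Hodge bundle $\pi_*\omega_{Y/\PP^1}$ has degree one.

\begin{lem}\label{lem:pencil}
Let $X$ satisfy Assumption~1. Then Assumption~2 holds if $-K_{X_0}$ is very ample, or if $X$ is Fano and $|D|$ has no base points.
\end{lem}

\begin{proof}
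Take a general pencil. Its total space is smooth by Bertini's theorem.

Suppose that $-K_{X_0}$ is very ample. On the smooth locus of $X_0$ the members have only nodes, as for any general pencil of hyperplane sections. The singular points of $X_0$ are isolated compound Du Val points. Each lies on one member, which is general among those through it and so has a rational double point there. Let $S\subset X$ be the preimage of a member. By inversion of adjunction \cite[Theorem~5.50]{KM}, and since $X\to X_0$ is small, $(X,S)$ is purely log terminal. Thus $S$ is normal, log terminal and Gorenstein, as required.

In the remaining case $|D|$ embeds the quotient of $X$ by an involution \cite{IP}. Away from the fixed locus we argue as before. Near a fixed component choose coordinates in which the involution is $(x,y)\mapsto(x,-y)$. A member has equation $h(x)+\sum h_{ij}(x)y_iy_j+\cdots$. In a general pencil the singular points of $h=0$ are non-degenerate. The pairs consisting of a point of the component and a member singular there form an irreducible variety of dimension $\dim|D|-1$. On it $\det(h_{ij})$ is not identically zero, because the $y_iy_j$ are independent in the cotangent space of the quotient. So the members of a general pencil have only nodes.
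\end{proof}

A Fano 3-fold has anticanonical base points only if it is No.~1 in the Mori--Mukai list for rank two, or the product of $\PP^1$ and a del Pezzo surface of degree one \cite{IP}.

Let $N=\Pic X$, with the form $(A,B)=D\cdot A\cdot B$. We use two facts from \cite[\S6]{CHNP}; the second is due to Beauville \cite{Bea} for Fano 3-folds. For smooth $S\in|D|$ the restriction $N\to H^2(S;\z)$ is a primitive embedding. After a very general small deformation of the pair $(X,S)$ we have $\Pic S=N$. In particular $N$ is even of signature $(1,\rho-1)$. Curve classes lie in the dual lattice $N^\vee$, and cup product with $D$ identifies $N_\C$ with $H^4(X;\C)$.

Fix a basis of $N$ consisting of nef classes. In the interior of the cone which it spans, fix an ample class $H$ which is not orthogonal to any $\beta\in N^\vee$ with $-2\leq(\beta,\beta)<0$.

\subsection{The Period Domain}
Let $\Lambda=\z\oplus N\oplus\z$, with the form
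\[
\bigl((r,b,a),(r',b',a')\bigr)=(b,b')-ra'-r'a .
\]
It has signature $(2,\rho)$. Let $\cQ\subset\PP(\Lambda_\C)$ be the quadric of isotropic lines, and put
\[
Z(\zeta)=\bigl(1,\zeta,\tfrac12(\zeta,\zeta)\bigr),\qquad \zeta\in N_\C .
\]
The period domain $\DD\subset\cQ$ consists of the $[Z(\zeta)]$ for which $\Im\zeta$ lies in the positive cone containing $H$. We say that $\zeta$ is \emph{near the cusp} if $\Im\zeta$ is a large multiple of a vector close to $H$. For $\lambda\in\Lambda_\RR$ we write $\ell_\lambda(\zeta)=(\lambda,Z(\zeta))$. A \emph{root} is a vector $\delta\in\Lambda$ with $(\delta,\delta)=-2$. We write $O^+$ for the group of isometries of a lattice which preserve $\DD$.

A modular form $\Psi(\zeta)$ of weight $k$ is regarded as an invariant function of degree $-k$ on the cone over $\DD$, by setting $\Psi(cZ(\zeta))=c^{-k}\Psi(\zeta)$. A meromorphic modular form is a quotient of two modular forms.

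\subsection{The Regularised Quantum Connection}
Let $V=H^{\mathrm{even}}(X;\C)$, with Poincar\'e pairing $\langle\cdot,\cdot\rangle$, and let $\mu$ act on $H^{2k}$ as $k$. The Novikov torus is $T=N\otimes\C^*$. For $t\in N_\C$ put $q^\beta=e^{t\cdot\beta}$, and let $\partial_A$ be the derivative along $A\in N_\C$. Our basis of $N$ gives coordinates $q_1,\dots,q_\rho$ in which $q^\beta$ is a monomial for every effective $\beta$. We always write $d=D\cdot\beta$.

The coefficient of $q^\beta$ in small quantum multiplication $A\star$ is an operator of degree $1-d$. Define $L_0=\mathrm{id}$, and $\langle L_\beta a,b\rangle=\langle a,b/(1-\psi)\rangle_{0,2,\beta}$ for $\beta\neq0$. Then $L=e^t\sum q^\beta L_\beta$ satisfies
\begin{equation}\label{eq:L}
\partial_AL=L\circ(A\star),
\end{equation}
and $L1$ is the $J$-function at $z=1$. With $(x)_j=\Gamma(x+j)/\Gamma(x)$ and a parameter $s$, put
\[
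I_s=e^t\sum_\beta q^\beta\,(s+D+1)_d\,L_\beta1 .
\]
The $H^0$-component of $I_0$ is the \emph{regularised quantum period}
\[
f(q)=1+\sum_{d\geq2}d!\,\langle\pt\,\psi^{d-2}\rangle_{0,1,\beta}\,q^\beta .
\]
Write the $H^2$-component of $I_0$ as $f\tau$. Then $\tau=t+O(q)$, and we call $\zeta=\tau/2\pi i$ the \emph{mirror map}.

Put $U=(1-D\star)^{-1}$. The second structure connection \cite{Man} is the system
\begin{equation}\label{eq:conn}
\partial_Au=u\circ(s+1-\mu)\,U\,(A\star)
\end{equation}
for a linear functional $u$ on $V$. The case $s=0$ is the \emph{regularised quantum connection}. In that case the constant functionals supported on $H^2$ are solutions. We write $\VV$ for the local system of solutions modulo these; it has rank $\rho+2$.

\section{Rational Curves in the Anticanonical Pencil}

Let $X_{0,n,\beta}$ be the space of genus-zero stable maps. For effective $\beta\neq0$, the sections of the pull-back of $\OO(D)$ form a vector bundle $E_\beta$ of rank $d+1$ on $X_{0,0,\beta}$. Put
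\[
n_\beta=\int_{[X_{0,0,\beta}]^{\vir}}c_d(E_\beta),\qquad F(\zeta)=\sum_{\beta\neq0}n_\beta\,\e(\beta\cdot\zeta),
\]
with $n_\beta=0$ if $\beta$ is not effective. By \cite{KKP}, $n_\beta$ is the genus-zero Gromov--Witten invariant of $Y$ in the fibre classes lying over $\beta$.

Let $\phi(w)$ be a vector-valued modular form for the Weil representation of $N$, with components $\phi_\kappa$ for $\kappa\in N^\vee/N$. For $\lambda=(r,b,a)\in\Lambda^\vee$ we write $c(\lambda)$ for the coefficient of $\e\bigl(\frac12(\lambda,\lambda)w\bigr)$ in $\phi_{b+N}$. We abbreviate $c(0,\beta,0)$ to $c(\beta)$.

\begin{lem}\label{lem:NL}
There is a weakly holomorphic form $\phi$ of weight $-1-\rho/2$ with the following properties.
\begin{enumerate}
\item If $\beta\in N^\vee$ and $H\cdot\beta>0$ then $n_\beta=\sum_{k\mid\beta}k^{-3}c(\beta/k)$.
\item If $(\lambda,\lambda)\leq-2$ then $c(\lambda)=0$, unless $\lambda$ is a root, in which case $c(\lambda)=-1$. If $-2<(\lambda,\lambda)<0$ then $c(\lambda)\geq0$.
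\end{enumerate}
\end{lem}

\begin{proof}
The $n_\beta$ are deformation invariant and Assumption~2 is an open condition. So we may suppose that some smooth member $S$ of the pencil has $\Pic S=N$.

Choose a finite cover $C\to\PP^1$, of degree $e$, over which $\pi$ has a simultaneous resolution. This is a family of $N$-polarised K3 surfaces. For $m>0$ and $\kappa\in N^\vee$, consider the divisor $\sum x^\perp$ in their period domain, where $x$ runs over the vectors of $(N^\perp)^\vee$ with $(x,x)=-2m$ and $\kappa+x\in H^2(S;\z)$. Let $\NL(m,\kappa)$ be $1/e$ times its degree on $C$. For $\kappa\in N$ let $\NL(0,\kappa)=-1$, which is $1/e$ times the degree of the dual Hodge bundle; otherwise let $\NL(0,\kappa)=0$. By theorems of Borcherds and Kudla--Millson \cite[\S0.2]{KMPS}, the series $\sum_m\NL(m,\kappa)\e(mw)$ are the components of a holomorphic modular form of weight $11-\rho/2$. Let $\phi$ be its product with
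\[
\eta(w)^{-24}=\sum_{h\geq-1}\nu(h)\e(hw)=\e(-w)+24+\cdots .
\]
Since $\Pic S=N$, no divisor $x^\perp$ contains the image of $C$. Hence $\NL(m,\kappa)\geq0$ for $m>0$, and (2) follows.

If $\pi$ were smooth, (1) would follow from \cite[Theorem~1]{MP} and the Yau--Zaslow formula. We show that the rational double points make no difference.

A K3 surface with rational double points has a universal deformation, with smooth base of dimension 20 and smooth total space. The deformation space of its minimal resolution is a finite cover of this base, branched along the locus of singular surfaces \cite{BW}. Embed each small disc in $\PP^1$ in its product with such a base, as the graph of the classifying map. By universality these germs glue. We obtain a complex manifold $B\supset\PP^1$ of dimension 21, and a proper flat family $\mathcal Y\to B$ extending $\pi$, with $\mathcal Y$ smooth.

Shrink $B$ so that $\mathcal Y$ lies in a tubular neighbourhood of $Y$, and so that the pull-back of a K\"ahler form on $Y$, in a class which restricts to $H$ on the fibres of $\pi$, is positive on all fibres. The space of genus-zero stable maps of class $\beta$ to the fibres is then proper over $B$. Its virtual class has dimension 20 and restricts to that of $Y$. Its push-forward $\mathcal Z_\beta$ to $B$ therefore has degree $n_\beta$ on $\PP^1$.

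Work on one of the local covers, choose a marking, and let $\omega$ be the period. A curve of class $\beta$ in a fibre determines a class $\alpha\in H^2(S;\z)$ whose projection to $N^\vee$ is $\beta$, and $(\omega,\alpha)=0$. Thus $\mathcal Z_\beta$ is a combination of the divisors $\{(\omega,\alpha)=0\}$. None of these is a branch divisor, because the branch divisors are cut out by classes orthogonal to $N$. So each multiplicity can be computed on a transverse disc centred at a smooth projective fibre. There it is zero unless $\alpha$ is effective, in which case it is the reduced invariant of $\alpha$ \cite[\S2]{MP}. By \cite[Theorem~1]{KMPS} the reduced invariant is
\[
\sum_{k\mid\alpha}k^{-3}\,\nu\bigl((\alpha,\alpha)/2k^2\bigr).
\]
If this sum is non-zero then $\alpha$ is effective, by Riemann--Roch and because $H\cdot\beta>0$. So the sum is the multiplicity in all cases, and
\[
\mathcal Z_\beta=\sum_{k\mid\beta}k^{-3}\sum_{\alpha}\nu\bigl(\tfrac12(\alpha,\alpha)\bigr)\,\{(\omega,\alpha)=0\},
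\]
where now $\alpha=\beta/k+x$ runs over the classes with projection $\beta/k$.

Along $C$ the period is orthogonal to $N$. A term with $x\neq0$ therefore restricts to $x^\perp$, which is empty unless $(x,x)<0$. A term with $x=0$ is the zero locus of a section of the dual Hodge bundle, and restricts to that bundle. Taking degrees gives (1).
\end{proof}

For $v\in\Lambda^\vee$ of negative norm, define the \emph{weight}
\[
m(v)=\sum_{\lambda\in\Lambda^\vee\cap\,\RR_{>0}v}c(\lambda)\,(\lambda,\lambda).
\]
If $m(v)\neq0$ we call $v^\perp\cap\DD$ a \emph{wall}. By Lemma~\ref{lem:NL}(2) the walls are locally finite in $\DD$, and:
\begin{equation}\label{eq:weights}
\begin{gathered}
\text{if $\delta$ is a root with $(\delta,\Lambda)=\z$ then $m(\delta)=2$;}\\
\text{if $m(v)>0$ then $v$ is proportional to a root.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:sing}
The series $F$ converges near the cusp, and continues analytically along every path in $\DD$ which avoids the walls. Near any point of $\DD$, each branch differs by a holomorphic function from
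\[
2\pi^2\sum_v m(v)\,\frac{\ell_v^2}{(v,v)}\log\ell_v ,
\]
where the sum has one term for each wall through the point.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:NL} we have $F=\sum_{H\cdot\beta>0}c(\beta)\operatorname{Li}_3(\e(\beta\cdot\zeta))$. This converges near the cusp, since $\log|c(\beta)|$ is at most a constant multiple of $1+|(\beta,\beta)|^{1/2}$.

Write $\zeta=x+iy$ and $y^2=(y,y)$. Let $\Box$ be the constant coefficient operator with $\Box\e(\beta\cdot\zeta)=-4\pi^2(\beta,\beta)\e(\beta\cdot\zeta)$. For holomorphic $h$ put
\[
\cE h=y^2\,\Box h-(\rho+2)\bigl(h-i\,\partial_yh\bigr),
\]
where $\partial_yh$ is the complex derivative of $h$ in the direction $y$. The function
\[
\frac1{2\pi i}\frac{d\phi}{dw}+\frac{\rho+2}{8\pi\Im w}\,\phi
\]
is an almost holomorphic modular form of weight $1-\rho/2$. Let $\Phi$ be its regularised theta lift to $\DD$ for the lattice $\Lambda$ \cite[\S6]{Bor}, and put $\Theta=-2\pi^2y^2\Phi$.

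By \cite[Theorem~7.1]{Bor}, near the cusp $\Phi$ is the sum of a function of $y$ alone and of the terms
\[
\sqrt{2y^2}\,c(\beta)\,\e(k\beta\cdot x)\int_0^\infty\Bigl(\frac{(\beta,\beta)}2+\frac{\rho+2}{8\pi\theta}\Bigr)
\exp\Bigl(-\frac{\pi k^2y^2}{2\theta}-\frac{2\pi\theta(\beta\cdot y)^2}{y^2}\Bigr)\frac{d\theta}{\theta^{3/2}}
\]
for $\beta\neq0$ and $k>0$. The integral is elementary, and this term equals
\[
c(\beta)\,\e(k\beta\cdot x)\,e^{-2\pi k|\beta\cdot y|}\Bigl(\frac{(\beta,\beta)}k+\frac{(\rho+2)(1+2\pi k|\beta\cdot y|)}{4\pi^2k^3y^2}\Bigr).
\]
Pairing $\beta$ with $-\beta$, we find that near the cusp
\begin{equation}\label{eq:cusp}
\Theta=\Re\cE F+(\text{a function of }y).
\end{equation}

By \cite[Theorem~6.2]{Bor}, near any point $Z_0\in\DD$ the function
\[
\Phi+\sum_{\pm\lambda}c(\lambda)\Bigl(2(\lambda,\lambda)-(\rho+2)\frac{|\ell_\lambda|^2}{y^2}\Bigr)\log|\ell_\lambda|
\]
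is real analytic. The sum is over the pairs $\pm\lambda$ of non-zero vectors of $\Lambda^\vee$ orthogonal to $Z_0$. For $\lambda=(r,b,a)$ and $\ell=\ell_\lambda$ we have
\[
\Box\ell^2=2(\lambda,\lambda)-2(\rho+2)r\ell,\qquad \ell-2i\,\partial_y\ell=\bar\ell-2ry^2 .
\]
Hence $\cE\ell^2=2(\lambda,\lambda)y^2-(\rho+2)|\ell|^2$, which is real. It follows that $\Re\cE(\ell^2\log\ell)$ differs from $(\cE\ell^2)\log|\ell|$ by a polynomial. Thus
\begin{equation}\label{eq:local}
\Theta-\Re\cE F_0\ \text{ is real analytic near }Z_0,\qquad F_0=2\pi^2\sum_{\pm\lambda}c(\lambda)\,\ell_\lambda^2\log\ell_\lambda .
\end{equation}

It remains to recover $h$ from $\Re\cE h$. We have $\cE h=p(\zeta,\bar\zeta)$, where
\[
p(\zeta,\xi)=-\tfrac14(\zeta-\xi,\zeta-\xi)\,\Box h(\zeta)-(\rho+2)\bigl(h(\zeta)-\tfrac12\partial_{\zeta-\xi}h(\zeta)\bigr)
\]
is a polynomial of degree at most two in $\xi$. The conjugate of $\cE h$ is annihilated by any three holomorphic derivatives. So every derivative of $p$ of order at least three in $\zeta$, evaluated at $\xi=\bar\zeta$, is a derivative of $2\Re\cE h$. Taylor's formula in $\xi$ then gives its value at $\xi=\zeta$. Now $p(\zeta,\zeta)=-(\rho+2)h$, and a fifth derivative of $p(\zeta,\zeta)$ involves only such derivatives of $p$. Moreover $\cE$ commutes with $\partial/\partial x_j$. We conclude that every sixth derivative of $h$ is obtained from the functions $\partial(\Re\cE h)/\partial x_j$ by linear differential operators with polynomial coefficients, which do not depend on $h$.

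Apply these operators to $\Theta$. By \eqref{eq:cusp}, the sixth derivatives of $F$ extend to real analytic, hence holomorphic, functions on the complement of the hyperplanes $\lambda^\perp$ with $c(\lambda)\neq0$. By \eqref{eq:local}, the sixth derivatives of $F-F_0$ extend across these hyperplanes near $Z_0$, and therefore so does $F-F_0$. Collecting proportional vectors in $F_0$ proves the lemma.
\end{proof}

\section{The Quantum Differential Structure}

\begin{lem}\label{lem:rational}
The operators $A\star$ are rational functions on $T$, regular at $q=0$.
\end{lem}

\begin{proof}
For degree reasons only classes with $0\leq d\leq4$ contribute.

If $d=0$ then $n_\beta$ is the Gromov--Witten invariant of $X$. By Lemma~\ref{lem:NL} these classes contribute
\[
\sum_{D\cdot\beta=0,\;H\cdot\beta>0}c(\beta)\,(A\cdot\beta)(A'\cdot\beta)(A''\cdot\beta)\,\frac{q^\beta}{1-q^\beta}
\]
to $\langle A\star A',A''\rangle$. The sum is finite, since $D^\perp$ is negative definite and $c(\beta)=0$ for $(\beta,\beta)<-2$.

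Now let $d>0$, and suppose that some primary invariant in class $\beta$ is non-zero. Given $A\in N$, a finite sequence of flops over $X_0$ leads to a smooth projective 3-fold on which $D+\varepsilon A$ is nef for some $\varepsilon>0$ \cite{Kol}. By \cite[Theorem~A]{LR} a flop preserves the primary invariants in every class which is not a multiple of a flopping class. So $\beta$ is effective on the new 3-fold, and $A\cdot\beta\geq-d/\varepsilon$. Letting $\pm A$ run through a basis, we see that there are finitely many such $\beta$.
\end{proof}

Let $T^\circ\subset T$ be the Zariski open set on which the $A\star$ are regular, $1-D\star$ is invertible, and the vectors $1$ and $(1-\mu)UA$, for $A$ in a basis of $N$, are linearly independent. These conditions hold at $q=0$, where $(1-\mu)UA=-DA-2D^2A$. Let $\widetilde T$ be the universal cover of $T^\circ$. We choose a base point at which $q$ is small and $t/2\pi i$ is near the cusp. Finally put
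\[
\cF=\tfrac16\int_X\tau^3+F(\zeta),\qquad\tau=2\pi i\zeta .
\]

\begin{lem}\label{lem:monodromy}
The functions $\Omega=fZ(\zeta)$ and $P=f^2\cF$ extend holomorphically from a neighbourhood of the base point to $\widetilde T$, and have the following properties.
\begin{enumerate}
\item Evaluation at $1\in V$ identifies $\VV$ with the span of the components of $\Omega$.
\item For every deck transformation $\sigma$ we have $\Omega\circ\sigma=\gamma\Omega$ with $\gamma\in O(\Lambda_\C)$, and $P\circ\sigma-P$ is a quadratic form in $\Omega$ with constant coefficients.
\item The map $\Pi=[\Omega]\colon\widetilde T\to\cQ$ is a local biholomorphism, and $(d\Omega,d\Omega)$ is a non-zero rational symmetric tensor on $T$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $Z(\tau)$ and $Z(\zeta)$ differ by a fixed similitude of $\Lambda_\C$. So we may prove the lemma with $\Omega=fZ(\tau)$.

\emph{A basis of solutions.} For $a\in H^{2k}$ put
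\[
\widehat La=e^t\sum_\beta q^\beta(s+D)_{d+1-k}\,L_\beta a,
\]
and define $\widehat L'$ in the same way with the index $d+2-k$. Both are regular at $s=0$. Comparing coefficients in \eqref{eq:L} gives $\partial_A\widehat L=\widehat L'\circ(A\star)$. The case $A=D$, together with $(x)_{j+1}=(x+j)(x)_j$, gives
\[
\widehat L'\circ(1-D\star)=\widehat L\circ(s+1-\mu).
\]
Hence every component of $\widehat L$ solves \eqref{eq:conn}.

For $\beta\neq0$ the $H^0$-component of $L_\beta a$ vanishes unless $d\geq k+1$, for degree reasons. So the $H^0$-component of $\widehat L$ is divisible by $s$, and we divide it by $s$. At $s=0$ the leading term of the resulting matrix, with $t=0$, is
\begin{equation}\label{eq:lead}
1\mapsto1+D,\qquad A\mapsto A,\qquad a\mapsto-a-Da\ \ (a\in H^4),\qquad\pt\mapsto\tfrac12\pt .
\end{equation}
This is invertible. We thus have a basis of solutions over $R=\C[s]/(s^2)$. By Lemma~\ref{lem:rational} the system \eqref{eq:conn} has logarithmic poles at $q=0$. So these solutions converge, and they continue to $\widetilde T$.

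\emph{Their values at $1$.} We have $\widehat L1=(s+D)I_s$. Write the $H^0$-component of $I_s$ as $f+sg+O(s^2)$. As $D$ is nef, the quantum Lefschetz theorem \cite[Theorem~2]{CG} and the string equation give
\[
(s+D)I_s=fe^{sg/f}e^\tau\Bigl(s+D+\sum_{\beta\neq0}e^{\tau\cdot\beta}\,\ev_*\frac{e_s(E_\beta)\cap[X_{0,1,\beta}]^{\vir}}{1-\psi}\Bigr),
\]
where $e_s$ is the equivariant Euler class. Modulo $s^2$, the class $e_s(E_\beta)\cap[X_{0,0,\beta}]^{\vir}$ is $s$ times a zero-cycle of degree $n_\beta$. By the divisor and dilaton equations the push-forward above is therefore $s\,n_\beta(\beta-2\pt)$. Write $\nabla$ for the gradient in $\tau$, with values in $H^4$. Then
\begin{equation}\label{eq:QL}
(s+D)I_s\equiv(f+sg)De^\tau+sf\bigl(1+\tau+\nabla\cF+(\tau\cdot\nabla\cF-2\cF)\,\pt\bigr)\pmod{s^2}.
\end{equation}
So the solutions indexed by $H^0$, $H^4$ and $H^6$ take at $1$ the values $\Omega+s\Xi\in\Lambda_\C\otimes R$, where
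\[
\Xi=gZ(\tau)+f\bigl(0,\nabla\cF,\tau\cdot\nabla\cF-2\cF\bigr).
\]
Those indexed by $H^2$ take the values $(f+sg)D+sf\tau$, which are $R$-linear combinations of the components of $\Omega+s\Xi$. The components of $\Omega$ are linearly independent. Statement (1) follows by comparing ranks. It also follows that a deck transformation acts by
\[
\Omega+s\Xi\mapsto(\gamma+s\gamma')(\Omega+s\Xi)
\]
for constant matrices $\gamma$ and $\gamma'$. The key identity is
\[
(\Omega,\Xi)=2f^2\cF=2P .
\]
It shows that $P$ extends to $\widetilde T$. Once we know that $\gamma$ is orthogonal, it also gives $P\circ\sigma=P+\frac12(\gamma\Omega,\gamma'\Omega)$.

\emph{The invariant form.} Let $s=0$. For a solution $u$ define $\bar u\in V$ by $\langle\bar u,a\rangle=u((1-\mu)a)$, and put $G(u,u')=\langle\bar u,U\bar u'\rangle$. The adjoint of $1-\mu$ is $\mu-2$, so $\partial_A\bar u=(\mu-2)(A\star)U\bar u$. Also $\partial_A(D\star)=\partial_D(A\star)=A\star-[\mu,A\star]$. Hence
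\[
\partial_AG=\bigl\langle U\bar u,\bigl((A\star)(1-\mu)+A\star-[\mu,A\star]+(\mu-2)(A\star)\bigr)U\bar u'\bigr\rangle=0 .
\]
So $G$ is a monodromy invariant form on $\VV$, and it can be evaluated on leading terms. Consider the solutions whose values at $1$ are $f$, $f\cdot(A,\tau)$ and $\frac12f\cdot(\tau,\tau)$. By \eqref{eq:lead} the leading terms of the corresponding $\bar u$ are $\pt$, $A$ and $D-1$. Pairing these through $(1-D)^{-1}$ gives exactly the dual of the form on $\Lambda$. Thus $\gamma$ is orthogonal, which proves (2).

At each point of $\widetilde T$, evaluation of solutions is an isomorphism $(1-\mu)V\to\Lambda_\C$. It sends $1$ to $\Omega$ and $(1-\mu)UA$ to $\partial_A\Omega$, and these vectors are independent by the choice of $T^\circ$. It also carries the dual of $G$, which is rational in $q$, to the form on $\Lambda_\C$. This proves (3).
\end{proof}

\begin{rem}
For $X=\PP^3$ with hyperplane class $p$, the coefficient of $sq$ in $e^{-t}(s+D)I_s$ is $24+304p+320p^2-640p^3$. So \eqref{eq:QL} gives $n_1=320$, the number of lines in a general pencil of quartic surfaces.
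\end{rem}

\section{Modularity Theorem for Weak Fano 3-folds}

Let $\Lambda_0\subset\Lambda$ be spanned by the roots of positive weight. By \eqref{eq:weights} it contains the vectors $\delta_A=\bigl(1,A,\frac12(A,A)+1\bigr)$ for $A\in N$. Since
\[
\delta_{A+B}-\delta_A-\delta_B+\delta_0=\bigl(0,0,(A,B)\bigr),
\]
it has finite index in $\Lambda$. It equals $\Lambda$ if the integers $(A,B)$ have no common factor. We put $\Gamma=O^+(\Lambda_0)$.

\begin{lem}\label{lem:boundary}
Every point of the boundary $\partial\DD\subset\cQ$ has arbitrarily small neighbourhoods $O$ such that $O\cap\DD$ is connected. Each of them meets infinitely many walls.
\end{lem}

\begin{proof}
The first claim holds because $\DD$ is a bounded convex domain in an affine chart of $\cQ$.

For the second, the points $[Z(x+iy_0)]$ with $x\in N_\QQ$ and $(y_0,y_0)=0$ are dense in $\partial\DD$, so it suffices to treat these. Let $v\in\Lambda$ be a non-zero multiple of $Z(x)$. Choose $v'\in\Lambda$ orthogonal to $v$ with $(v',v')\neq0$, and choose $\delta=\delta_A$ with $(\delta,v)\neq0$. The vectors
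\[
(r_n,b_n,a_n)=\delta+n(\delta,v)v'-n(\delta,v')v-\tfrac12n^2(v',v')(\delta,v)v
\]
are the images of $\delta$ under Eichler transvections of $\Lambda$, so they define walls by \eqref{eq:weights}. As $n\to\infty$ we have $|r_n|\to\infty$ and $b_n/r_n\to x$. The $n$th wall has equation
\[
(\zeta-b_n/r_n,\,\zeta-b_n/r_n)=-2/r_n^2 .
\]
It contains $b_n/r_n+i(y_0+\varepsilon_nH)$ for suitable positive $\varepsilon_n\to0$, and these points tend to $x+iy_0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective 3-fold satisfying Assumptions~1 and~2.
\begin{enumerate}
\item The mirror map $\zeta$ continues analytically along every path in $T^\circ$, with values in $\DD$. The monodromy group of the regularised quantum connection, acting on the vector $\bigl(f,f\zeta,\frac12f\cdot(\zeta,\zeta)\bigr)$, is a subgroup of finite index in $\Gamma$.
\item The induced map $T^\circ\to\Gamma\backslash\DD$ is a dominant, generically finite morphism of algebraic varieties. In particular $\VV$ underlies an integral polarised variation of Hodge structure of type $(1,\rho,1)$, pulled back from the orbifold $\Gamma\backslash\DD$.
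\item If $\Psi$ is a meromorphic modular form of weight $k$ for $\Gamma$, then $\Psi(\zeta(q))/f(q)^k$ is a rational function of $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Regard $\cF$ as a multivalued function of degree two on the cone over $\DD$, so that $P=\cF(\Omega)$ near the base point. It has the singularities described in Lemma~\ref{lem:sing}. In particular its monodromy around the wall $v^\perp$ is the quadratic form
\begin{equation}\label{eq:jump}
4\pi^3i\,m(v)\,\frac{(v,Z)^2}{(v,v)} .
\end{equation}

\emph{The image of $\Pi$ lies in $\DD$.} Let $W$ be the component of $\Pi^{-1}(\DD)$ containing the base point. The complement in $W$ of the preimage of the walls is connected, so on it $P$ is locally a branch of $\cF(\Omega)$. Since $P$ is holomorphic and $\Pi$ is a local biholomorphism, $\Pi(W)$ meets no wall.

Suppose that $W$ has a boundary point in $\widetilde T$. Its image lies in $\partial\DD$. Choose a neighbourhood of it which $\Pi$ maps isomorphically onto a set $O$ as in Lemma~\ref{lem:boundary}. As $O\cap\DD$ is connected, it lies in $\Pi(W)$. But it meets a wall, which is a contradiction. Hence $W=\widetilde T$.

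\emph{The monodromy lies in $\Gamma$.} Let $\gamma$ be a monodromy transformation. By Lemma~\ref{lem:monodromy}(2), near the image of the base point a branch of $\cF(\gamma Z)$ differs from a branch of $\cF(Z)$ by a quadratic form. Let $W'$ be the component of $\DD\cap\gamma^{-1}\DD$ containing that point. Continue this identity through $W'$, and compare the monodromies \eqref{eq:jump} of its two sides. We find that the walls and their preimages under $\gamma$ coincide in $W'$. More precisely, for corresponding walls $v^\perp$ and $v'^\perp$ we have
\[
m(v)\frac{(v,Z)^2}{(v,v)}=m(v')\frac{(v',\gamma Z)^2}{(v',v')}
\]
on the cone over $\cQ$. So $\gamma v$ is proportional to $v'$, and $m(v)=m(v')$.

Suppose that $W'\neq\DD$. Then some point of $\DD$ lies in the boundary of $W'$, and hence in the boundary of $\gamma^{-1}\DD$. By Lemma~\ref{lem:boundary} it has a neighbourhood $O$, relatively compact in $\DD$, such that $O\cap\gamma^{-1}\DD$ is connected and meets infinitely many preimages of walls. This intersection lies in $W'$. So $O$ meets infinitely many walls, contradicting their local finiteness.

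Thus $\gamma\DD\subset\DD$. The same applies to $\gamma^{-1}$, so $\gamma$ preserves $\DD$ and permutes the walls, respecting their weights. By \eqref{eq:weights} it sends each root of positive weight to a multiple of such a root. The multiple is $\pm1$ because $\gamma$ is orthogonal. Hence $\gamma\in\Gamma$.

\emph{Algebraicity.} Let $\Gamma'\subset\Gamma$ be a torsion-free normal subgroup of finite index, and let $T'\to T^\circ$ be the corresponding connected finite \'etale cover. By Borel's theorem \cite{Borel}, every holomorphic map from a smooth algebraic variety to $\Gamma'\backslash\DD$ is a morphism. The map $T'\to\Gamma'\backslash\DD$ induced by $\Pi$ is therefore an \'etale morphism, and this gives (2). A dominant morphism of smooth connected varieties induces a map on fundamental groups whose image has finite index. This completes the proof of (1).

For (3) we may assume $k\geq0$. The function $\Psi(\Omega)=\Psi(\zeta)/f^k$ is single-valued and meromorphic on $T^\circ$. The symmetric tensor $\Psi(Z)^2(dZ,dZ)^k$ descends to $\Gamma'\backslash\DD$. It is rational there, because modular forms and the Gauss--Manin connection are algebraic. Its pull-back $\Psi(\Omega)^2(d\Omega,d\Omega)^k$ is therefore rational. By Lemma~\ref{lem:monodromy}(3) so is $\Psi(\Omega)^2$, and hence so is $\Psi(\Omega)$.
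\end{proof}

\begin{rem}
The results quoted from \cite{CHNP} hold whenever $X\to X_0$ contracts no divisor to a point. Apart from these, the proof of Theorem~\ref{thm:main} uses the smallness of $X\to X_0$ only in Lemma~\ref{lem:rational}. So the theorem extends to any such semi-Fano 3-fold which satisfies Assumption~2 and whose small quantum product is rational.
\end{rem}

\subsection{Mirror Families}

\begin{cor}\label{cor:mirror}
Under Assumptions~1 and~2, the regularised quantum connection is of geometric origin: on a finite \'etale cover of $T^\circ$, the local system $\VV$ is a direct summand of the cohomology of an abelian scheme.

Suppose also that $\Lambda$ embeds primitively in the K3 lattice, as it does when $\rho\leq9$. Then, on a finite \'etale cover of a Zariski open subset of $T$, there is a family of K3 surfaces whose very general member has transcendental lattice $\Lambda$. It carries an algebraic relative 2-form whose periods are $f$, $f\zeta$ and $\frac12f\cdot(\zeta,\zeta)$.
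\end{cor}

\begin{proof}
Take $\Gamma'$ to be a sufficiently small congruence subgroup. For the first statement, pull back the Kuga--Satake abelian scheme \cite{Del} from $\Gamma'\backslash\DD$. For the second, a Zariski open subset of $\Gamma'\backslash\DD$ carries a family of $\Lambda^\perp$-polarised K3 surfaces \cite{Dol}, which we pull back. The section $\Omega$ of the Hodge bundle is algebraic by Theorem~\ref{thm:main}(3). An even lattice of signature $(2,\rho)$ and rank at most 11 embeds primitively in the K3 lattice \cite{Nik}.
\end{proof}

The theorem also restricts the lattices which can occur as $\Pic X$.

\begin{cor}
Under Assumptions~1 and~2, the modular variety $\Gamma\backslash\DD$ is unirational.
\end{cor}

\begin{proof}
It is dominated by an open subset of the torus $T$.
\end{proof}

For $\rho=1$ this says that a modular curve has genus zero, as observed in \cite{Gol}. At the other extreme, Lemma~\ref{lem:pencil} shows that both corollaries apply to every smooth projective small resolution of a nodal quartic 3-fold. For the Burkhardt quartic one has $\rho=16$.

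\section{The Quantum Period of Rank-2 Fano 3-fold No. 17}

Let $X$ be the blow-up of a quadric 3-fold along an elliptic curve of degree five, the example studied in \cite{Str}. Let $\xi$ be the pull-back of the hyperplane class, let $E$ be the exceptional divisor, and put $p=2\xi-E$. Then $D=p+\xi$, and the table of coefficients in \cite{Str} gives
\[
f=1+10q_1q_2+12q_1^2q_2+30q_1q_2^2+390q_1^2q_2^2+24q_1q_2^3+\cdots .
\]
From $\xi^3=2$, $\xi^2E=0$, $\xi E^2=-5$ and $E^3=-15$ we find
\[
(p,p)=4,\qquad(p,\xi)=7,\qquad(\xi,\xi)=6 .
\]
These integers have no common factor, so $\Gamma=O^+(\Lambda)$. Write the mirror map as $\zeta=\zeta_1p+\zeta_2\xi$, and put
\[
w_1=2\zeta_1+\zeta_2,\qquad w_2=\zeta_1+3\zeta_2 .
\]
Then $\frac12(\zeta,\zeta)=w_1w_2$. This identifies $\DD$ with a product of two upper half-planes, and $\Lambda$ with a sublattice of index five in the sum of two hyperbolic planes.

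The group $\Lambda^\vee/\Lambda$ is cyclic of order 25, so this overlattice is the only one of index five, and $\Gamma$ preserves it. Thus $\Gamma$ lies in the group generated by $SL_2(\z)\times SL_2(\z)$ and the exchange of $w_1$ and $w_2$. Put $j_i=j(w_i)$. We apply Theorem~\ref{thm:main}(3) to $j_1+j_2$, to $j_1j_2$ and to $E_4(w_1)E_4(w_2)$, and use the classical identity $E_4^{1/4}={}_2F_1(\frac1{12},\frac5{12};1;1728/j)$.

\begin{cor}
The series $j_1+j_2$ and $j_1j_2$ are rational functions of $q_1$ and $q_2$. There is a rational function $h(q_1,q_2)$ such that
\[
f=h^{1/4}\;{}_2F_1\Bigl(\tfrac1{12},\tfrac5{12};1;\frac{1728}{j_1}\Bigr)\,{}_2F_1\Bigl(\tfrac1{12},\tfrac5{12};1;\frac{1728}{j_2}\Bigr).
\]
\end{cor}

\begin{thebibliography}{99}
\bibitem{Bea} A.~Beauville, \emph{Fano threefolds and K3 surfaces}, The Fano Conference, Univ. Torino, 2004, 175--184.
\bibitem{Bor} R.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998), 491--562.
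\bibitem{Borel} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.
\bibitem{BW} D.~Burns and J.~Wahl, \emph{Local contributions to global deformations of surfaces}, Invent. Math. 26 (1974), 67--88.
\bibitem{CCGK} T.~Coates, A.~Corti, S.~Galkin and A.~Kasprzyk, \emph{Quantum periods for 3-dimensional Fano manifolds}, Geom. Topol. 20 (2016), 103--256.
\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007), 15--53.
\bibitem{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini, \emph{Asymptotically cylindrical Calabi--Yau 3-folds from weak Fano 3-folds}, Geom. Topol. 17 (2013), 1955--2059.
\bibitem{CM} J.~Cutrone and N.~Marshburn, \emph{An update on the classification of rank 2 weak Fano threefolds}, arXiv:2408.13097.
\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972), 206--226.
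\bibitem{dWKLL} B.~de Wit, V.~Kaplunovsky, J.~Louis and D.~L\"ust, \emph{Perturbative couplings of vector multiplets in $N=2$ heterotic string vacua}, Nuclear Phys. B 451 (1995), 53--95.
\bibitem{Dol} I.~Dolgachev, \emph{Mirror symmetry for lattice polarized K3 surfaces}, J. Math. Sci. 81 (1996), 2599--2630.
\bibitem{DHKOP} C.~Doran, A.~Harder, L.~Katzarkov, M.~Ovcharenko and V.~Przyjalkowski, \emph{Modularity of Landau--Ginzburg models}, arXiv:2307.15607.
\bibitem{Gal} S.~Galkin, \emph{Fano--Mathieu correspondence}, arXiv:1809.02738.
\bibitem{Gol} V.~Golyshev, \emph{Classification problems and mirror duality}, London Math. Soc. Lecture Note Ser. 338 (2007), 88--121.
\bibitem{HM} J.~Harvey and G.~Moore, \emph{Algebras, BPS states, and strings}, Nuclear Phys. B 463 (1996), 315--368.
\bibitem{IMM} H.~Iritani, E.~Mann and T.~Mignon, \emph{Quantum Serre theorem as a duality between quantum $D$-modules}, Int. Math. Res. Not. (2016), 2828--2888.
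\bibitem{IP} V.~Iskovskikh and Yu.~Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem{KKP} B.~Kim, A.~Kresch and T.~Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003), 127--136.
\bibitem{KMPS} A.~Klemm, D.~Maulik, R.~Pandharipande and E.~Scheidegger, \emph{Noether--Lefschetz theory and the Yau--Zaslow conjecture}, J. Amer. Math. Soc. 23 (2010), 1013--1040.
\bibitem{Kol} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. 113 (1989), 15--36.
\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001), 151--218.
\bibitem{Man} Yu.~Manin, \emph{Frobenius manifolds, quantum cohomology, and moduli spaces}, Amer. Math. Soc., 1999.
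\bibitem{MP} D.~Maulik and R.~Pandharipande, \emph{Gromov--Witten theory and Noether--Lefschetz theory}, Clay Math. Proc. 18 (2013), 469--507.
\bibitem{Nik} V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. 14 (1980), 103--167.
\bibitem{OW} G.~Oberdieck and B.~Williams, \emph{Quasi-modular forms for the orthogonal group and Gromov--Witten theory of Enriques surfaces}, arXiv:2505.09535.
\bibitem{Str} A.~Strangeway, \emph{A reconstruction theorem for quantum cohomology of Fano bundles on projective space}, arXiv:1302.5089.
\bibitem{Ueda} K.~Ueda, \emph{Mirror symmetry and K3 surfaces}, Handbook for Mirror Symmetry of Calabi--Yau and Fano Manifolds, International Press, 2020.
\end{thebibliography}

\end{document}
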